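# Weierstrass-type functions with Lipschitz generators: Hausdorff dimension and local times

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $g$ be a $1$-periodic Lipschitz function and let $W(x)=\sum_{k\ge0}\lambda^kg(b^kx)$, where $1/b<\lambda<1$. We prove that either $W$ is Lipschitz or its graph has Hausdorff dimension $2+\log_b\lambda$. This holds for every integer, rational or transcendental $b>1$, and more generally whenever $1/b$ is not an algebraic integer. For rational $b$ we also prove that every non-Lipschitz $W$ has a local time. In particular, the classical Weierstrass function has a local time.

## 1. Introduction

Throughout, $b>1$, $1/b<\lambda<1$, and $g$ is a real function on $\mathbb T=\mathbb R/\mathbb Z$. Put
$$W(x)=\sum_{k\ge0}\lambda^kg(b^kx),\qquad \alpha=-\log_b\lambda\in(0,1).$$
If $g$ is Lipschitz, then $W$ is $\alpha$-Hölder, so its graph has dimension at most $2-\alpha$. Hu and Lau [HL] proved that either $W$ is Lipschitz or its graph has box and packing dimension $2-\alpha$. The long-standing problem is whether the same dichotomy holds for Hausdorff dimension. See [RS] for its history and [Re] for a vector-valued form of the conjecture.

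### Previous results

General lower bounds for the Hausdorff dimension, not reaching $2-\alpha$, are due to Przytycki–Urbański [PU] and Mauldin–Williams [MW]. The main exact results are these.

- For integer $b$ and $g=\cos2\pi x$, the dimension is $2-\alpha$, by Barański–Bárány–Romanowska [BBR] and Shen [Sh]. The Takagi case, $b=2$ and $g=\operatorname{dist}(x,\mathbb Z)$, is due to Bárány–Hochman–Rapaport [BHR].
- For integer $b$, Ren and Shen [RS] proved the dichotomy for analytic $g$. Li, Pan, Tong and Xu [LPTX, Theorem F] extended it to $g\in C^r$ with $r>1$.
- For all real $b>1$, Liu [Li] proved the dichotomy for analytic $g$, following work of Iuzhakov on the cosine that is described there. Liu's Theorems 3.1 and 4.1 also cover $g\in C^2$ when $b$ is transcendental.

These results leave the dichotomy for Lipschitz $g$, and even for $C^1$ $g$, open in every base.

A finer question is whether $W$ has a *local time*, meaning that its occupation measure $W_*(\mathrm{Leb}|_{[0,1]})$ is absolutely continuous. Geman and Horowitz [GH] asked in 1980 which explicit Fourier series have this property. The answer is negative for the Takagi function at the endpoint $\alpha=1$ [Bu]. It is positive almost surely for random amplitudes [Ro], and for a prevalent $g$ when $b$ is an integer (Buczolich–Käenmäki–Maga [BKM]). Local times for certain trigonometric Weierstrass curves were announced in [Im]. I know of no earlier result covering the classical function for all $\lambda$.

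### New results

Call $b>1$ *admissible* if $1/b$ is not an algebraic integer. Every rational $b>1$ and every transcendental $b>1$ is admissible.

**Theorem 1.** *Let $b$ be admissible and let $g$ be Lipschitz. Then either $W$ is Lipschitz on $\mathbb R$, or*
$$\dim_H\{(x,W(x)):x\in E\}=2-\alpha$$
*for every measurable $E\subset\mathbb R$ of positive Lebesgue measure.*

**Theorem 2.** *Let $b$ be rational, let $g$ be Lipschitz, and suppose that $W$ is not Lipschitz. Let $f=W+\varphi$, where $\varphi$ is any Lipschitz function. Then $\nu_f=f_*(\mathrm{Leb}|_{[0,1]})$ is absolutely continuous, and*
$$\dim_H\{x\in[0,1]:f(x)=y\}=1-\alpha\qquad\text{for $\nu_f$-almost every }y.$$

If $g$ has a global extremum at $0$, then
$$|W(b^{-n}/2)-W(0)|\ge\lambda^n|g(1/2)-g(0)|.\tag{1}$$
So $W$ is not Lipschitz for $g=\cos2\pi x$ or $g=\operatorname{dist}(x,\mathbb Z)$. Thus the classical Weierstrass and Takagi functions have local times for every integer $b\ge2$ and every $\lambda\in(1/b,1)$.

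Section 6 shows that both theorems fail if $g$ is only assumed Hölder, with any exponent below $1$. For the countably many non-admissible bases, such as the golden ratio, I prove nothing, and Liu's theorem remains the best result there.

### Method

The key idea of [BKM] is to construct a finite family of Weierstrass functions, mainly from translates of one generator, that separates pairs of points quantitatively. This embedding is then used as a space of perturbations. The perturbations change $g$, so the conclusions hold only for almost every generator.

We construct such a family without changing $g$, by translating its *phases* (Lemma 3). These translations preserve the distribution of the blow-ups of $W$. The perturbation argument therefore gives information about $W$ itself.

Several other ideas have antecedents. The bilateral series below goes back to [KMY, MW], and the phase group appears in [Li]. Separating two points of a level set by a measure-preserving change is related to the drift argument of Benoist–Quint [BQ] and to the moving-fibre method of [Wu, LPTX]. We implement it with a martingale, and need no inverse theorem from additive combinatorics. Measuring smoothness by Gaussian convolution, and multiplying the gains from independent summands, is in the spirit of Kittle [Ki].

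In Sections 2–5, $b$ is admissible, $g$ is Lipschitz, and $W$ is not Lipschitz. We write $\gamma=(b\lambda)^{-1}=b^{\alpha-1}<1$.

## 2. An embedding by phase translations

Let $\iota(t)=(b^kt\bmod1)_{k\in\mathbb Z}$. Let $X$ be the closure of $\iota(\mathbb R)$ in $\mathbb T^{\mathbb Z}$, and let $m$ be its Haar probability measure. The shift $(S\theta)_k=\theta_{k+1}$ satisfies $S\iota(t)=\iota(bt)$. It is therefore an automorphism of $X$, and it preserves $m$.

The character $\theta\mapsto\exp(2\pi i\sum n_k\theta_k)$ takes the value $e^{2\pi i\xi t}$ at $\iota(t)$, where $\xi=\sum n_kb^k$. So the dual group of $X$ is $\mathbb Z[b,b^{-1}]\subset\mathbb R$, and $S$ acts on it by multiplication by $b$. No nontrivial character has a finite orbit, so $S$ is ergodic. Also, for continuous $\Phi$,
$$\frac1L\int_0^L\Phi(\theta+\iota(t))\,dt\longrightarrow\int\Phi\,dm\qquad(L\to\infty),\quad\text{uniformly in }\theta,\tag{2}$$
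as one checks on characters.

For $\theta\in X$ define
$$F_\theta(t)=\sum_{k\in\mathbb Z}\lambda^k\big(g(\theta_k+b^kt)-g(\theta_k)\big).$$
The $k$-th term has modulus at most $\operatorname{Lip}(g)\lambda^k\min(1,b^k|t|)$. Hence $F$ is jointly continuous, and $|F_\theta(t)|\le H|t|^\alpha$ for a constant $H$. Moreover
$$F_\theta(t+s)=F_\theta(t)+F_{\theta+\iota(t)}(s),\qquad F_\theta(b^{-n}t)=\lambda^nF_{S^n\theta}(t).\tag{3}$$
The terms with $k<0$ have a Lipschitz sum, so $W-F_0$ is Lipschitz.

For $\tau\in X$ put $\Delta_\tau(\theta,s)=F_{\theta+\tau}(s)-F_\theta(s)$. By (3),
$$\Delta_\tau(\theta,t+s)-\Delta_\tau(\theta,t)=\Delta_\tau(\theta+\iota(t),s),\tag{4}$$
$$\Delta_{S^n\tau}(\theta,s)=\lambda^{-n}\Delta_\tau(S^{-n}\theta,b^{-n}s).\tag{5}$$

**Lemma 3 (embedding).** *For each $\varepsilon\in(0,1)$ there are $d\in\mathbb N$ and $c,a_0>0$ with the following property. For every $a\ge a_0$ there are $\tau_1,\dots,\tau_d\in X$ and a closed set $X_a\subset X$ with $m(X_a)\ge1-\varepsilon$ such that*

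1. *$\max_i|\Delta_{\tau_i}(\theta,s)|\le\varepsilon|s|/a$ for all $\theta\in X$ and $s\in\mathbb R$;*
2. *$\max_i|\Delta_{\tau_i}(\theta,s)|\ge c|s|/a$ for all $\theta\in X_a$ and $|s|\le a$.*

*Proof.* The subgroup $N_n=\{\tau\in X:\tau_k=0\text{ for all }k\ge n\}$ is the annihilator of $b^n\mathbb Z[b]$. Admissibility implies that $b$ is not a unit of the Noetherian domain $\mathbb Z[b]$. Krull's intersection theorem gives $\bigcap_{n\ge0}b^n\mathbb Z[b]=\{0\}$. By duality, $\bigcup_nN_n$ is dense in $X$.

Suppose that $\Delta_\tau\equiv0$ for every $\tau\in\bigcup_nN_n$. Then $F_\theta$ does not depend on $\theta$. Each coordinate $\theta_k$ is uniformly distributed, so $F_0(t)=\int F_\theta(t)\,dm=0$. This makes $W$ Lipschitz, a contradiction.

We can therefore fix $\tau\in\bigcup_nN_n$ with $\Delta_\tau\not\equiv0$. All terms of $\Delta_\tau$ with large $k$ vanish. So $\Delta_\tau(\theta,\cdot)$ is $\Lambda_0$-Lipschitz, with $\Lambda_0$ independent of $\theta$.

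Lipschitz functions are differentiable almost everywhere. By (4) and Fubini, the limit $\lim_{s\to0}\Delta_\tau(\theta,s)/s$ exists for $m$-almost every $\theta$. If it vanished almost everywhere, then (4) and Fubini would give $\Delta_\tau(\theta,\cdot)\equiv0$ for almost every $\theta$, and hence for all $\theta$ by continuity. So for some $c_0>0$ the closed set
$$E_0=\{\theta:|\Delta_\tau(\theta,s)|\ge c_0|s|\text{ for all }|s|\le c_0\}$$
has positive measure. By ergodicity, choose $d$ with $m(\bigcup_{i=1}^dS^iE_0)\ge1-\varepsilon$.

Given $a$, let $n$ be the least integer with $\Lambda_0\gamma^n\le\varepsilon/a$. Put
$$\tau_i=S^{n+i}\tau,\qquad X_a=\bigcup_{i=1}^dS^{n+i}E_0.$$
Assertion 1 follows from (5). If $\theta\in S^{n+i}E_0$ and $|s|\le c_0b^n$, then (5) also gives
$$|\Delta_{\tau_i}(\theta,s)|\ge c_0\gamma^{n+i}|s|\ge\frac{c_0\gamma^{d+1}\varepsilon}{\Lambda_0}\cdot\frac{|s|}{a}.$$
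Finally $b^n\ge(\Lambda_0a/\varepsilon)^{1/(1-\alpha)}$, so $c_0b^n\ge a$ for large $a$. ∎

## 3. The smoothing estimate

Let $G$ be the standard Gaussian density and let $Z$ be a standard Gaussian variable. Let $\xi$ be bounded, independent of $Z$, with law $\sigma$. Then $Y=\xi+Z$ has density $p=G*\sigma$, and $\mathbb E[Z\mid Y]=-(p'/p)(Y)$. Consequently
$$\|G'*\sigma\|_1=\mathbb E\big|\mathbb E[Z\mid Y]\big|,\qquad \int\frac{p'^2}{p}=\mathbb E\big(\mathbb E[Z\mid Y]^2\big)\le3^{1/3}\|G'*\sigma\|_1^{2/3}.\tag{6}$$
The last step is Hölder's inequality together with $\mathbb EZ^4=3$.

Put $\Psi(z)=(z,z^2,\cosh2z)$.

**Lemma 4.** *Let $(a_v)_{v\in B}$ be a finite family of reals. Let $w$ be uniform on $B$ and independent of $Z$. Put $Y=a_w+Z$ and*
$$s(y)=\mathbb E[Z\mid Y=y]=\frac{\sum_v(y-a_v)G(y-a_v)}{\sum_vG(y-a_v)}.$$
*There is an absolute constant $C_0$ such that the following hold.*

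*(a) We have $s'(Y)=1-\operatorname{Var}(Z\mid Y)$ and $\sup_{|u|\le1}|s''(Y+u)|\le C_0\,\mathbb E[\cosh2Z\mid Y]^2$.*

*(b) If all the numbers $\tilde a_v-a_v$ lie in an interval of length $\eta$, and $\tilde Y=\tilde a_w+Z$, then*
$$\mathbb E\big|\mathbb E[\Psi(Z)\mid\tilde Y]-\mathbb E[\Psi(Z)\mid Y]\big|\le C_0\eta.$$

*Proof.* (a) The number $s(Y+u)-u$ is the mean of the conditional law of $Z$ given $Y$, reweighted by $e^{-uZ}$. Its first derivative in $u$ is minus the variance of that law. Its second derivative is the third central moment. For $|u|\le1$, the modulus of that moment is at most
$$8\,\frac{\mathbb E[|Z|^3e^{|Z|}\mid Y]}{\mathbb E[e^{-|Z|}\mid Y]}\le48\,\mathbb E[e^{2|Z|}\mid Y]^2.$$
This proves (a), since $e^{2|z|}\le2\cosh2z$.

(b) For $0\le t\le1$ put $a_v(t)=a_v+t(\tilde a_v-a_v)$ and $z_v=Z+a_w(t)-a_v(t)$. Then $|\dot z_v|\le\eta$. Let $\langle\cdot\rangle$ denote the average over $v$ with weights proportional to $G(z_v)$. For any function $h$ we have $\langle h(z)\rangle=\mathbb E[h(Z)\mid a_w(t)+Z]$.

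If $h$ is a coordinate of $\Psi$, then
$$\frac d{dt}\langle h(z)\rangle=\langle h'(z)\dot z\rangle-\big(\langle h(z)z\dot z\rangle-\langle h(z)\rangle\langle z\dot z\rangle\big).$$
The modulus of this is at most $\eta\big(\langle|h'(z)|\rangle+\langle h(z)^2\rangle^{1/2}\langle z^2\rangle^{1/2}\big)$. Its expectation is therefore at most $\eta(\mathbb E|h'(Z)|+\|h(Z)\|_2)$. Integrate over $t$. ∎

The next proposition is the main step. Put $\kappa=(1-\alpha)/2$, and let
$$\sigma_\theta^{J,P}=2^{-J}\sum_{0\le v<2^J}\delta_{F_\theta(vP)}.$$

**Proposition 5.** *As $J\to\infty$,*
$$\epsilon_J:=\sup_{1\le P\le2^{\kappa J}}\int\|G'*\sigma_\theta^{J,P}\|_1\,dm(\theta)\longrightarrow0.$$

*Proof.* Choose $P=P(J)\in[1,2^{\kappa J}]$ arbitrarily. Let $\theta,w,Z$ be independent, with $\theta$ distributed by $m$ and $w$ uniform on $\{0,\dots,2^J-1\}$. Put
$$Y=F_\theta(wP)+Z.$$
For $0\le n\le J$, let $B_n$ be the dyadic block of $2^n$ integers containing $w$. Let $\mathcal G_n$ be the $\sigma$-algebra generated by $(\theta,Y,B_n)$, so that $\mathcal G_J\subset\dots\subset\mathcal G_0$. Define
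$$M_n=\mathbb E[\Psi(Z)\mid\mathcal G_n],\qquad V_n=\operatorname{Var}(Z\mid\mathcal G_n),\qquad Q_n=\mathbb E[\cosh2Z\mid\mathcal G_n].$$
Given $(\theta,B_n)$, we are in the setting of Lemma 4, with $a_v=F_\theta(vP)$ for $v\in B_n$. Write $s_{\theta,B_n}$ for the corresponding function $s$.

Given $(\theta,w,Z)$, sample $w_n$ from the distribution $\mathbb P(w\in\cdot\mid\mathcal G_n)$. Then
$$(\theta,Y,B_n,w_n)\text{ has the same law as }(\theta,Y,B_n,w).\tag{7}$$
Fix $\beta\in(0,1)$.

**Step 1: when $w_n$ and $w$ lie in different halves of $B_n$, the variance $V_n$ is usually close to $1$.** We claim that
$$\frac1J\sum_{n=1}^J\mathbb P\big(V_n\le1-\beta,\ w_n\notin B_{n-1}\big)\longrightarrow0.\tag{8}$$

Let $r=\lfloor\sqrt J\rfloor$. In this step only, take $n$ uniform on $\{r,\dots,J\}$ and independent of everything else. It suffices to show that the event in (8) has probability tending to zero. Martingale increments are orthogonal, so
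$$\mathbb E|M_{n-r}-M_n|^2\le\frac{r\,\mathbb E|\Psi(Z)|^2}{J-r+1}\longrightarrow0.\tag{9}$$

Fix a small $\varepsilon>0$. For large $J$, apply Lemma 3 with $a=2^nP$. The translations $\tau_i$ depend on $n$ and $J$, but $d$ and $c$ do not. Put $h_i(v)=\Delta_{\tau_i}(\theta,vP)$. By (4),
$$|h_i(v)-h_i(v')|\le\varepsilon2^{-n}|v-v'|.\tag{10}$$

A superscript $i$ denotes a quantity built from $(\theta+\tau_i,w,Z)$ in place of $(\theta,w,Z)$. Thus $Y^i=Y+h_i(w)$. Given $n$, the two triples have the same law, so (9) also holds for $M^i$. By (10) and Lemma 4(b), applied on $B_{n-r}$,
$$\mathbb E|M^i_{n-r}-M_{n-r}|\le C_02^{-r}.$$
Combining these three estimates gives
$$\mathbb E|M^i_n-M_n|\longrightarrow0.\tag{11}$$

Write $s=s_{\theta,B_n}$ and $s_i=s_{\theta+\tau_i,B_n}$. The first coordinate of (11) says that
$$\mathbb E\big|s_i(Y+h_i(w))-s(Y)\big|\longrightarrow0.$$
By (7), the same holds with $h_i(w_n)$ in place of $h_i(w)$. Put $u_i=h_i(w_n)-h_i(w)$. Subtracting these two statements, and using (11) and the $L^2$-boundedness of $M_n$, we find that
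$$e_J:=\max_{i\le d}\Big(|s_i(Y^i+u_i)-s_i(Y^i)|+|V_n^i-V_n|+|Q^i_n-Q_n|\Big)$$
tends to zero in probability.

Now discard three events:

- $\theta+\iota(wP)\notin X_a$, which has probability at most $\varepsilon$;
- $\operatorname{dist}(w,B_n\setminus B_{n-1})\le\varepsilon2^n$, which has probability at most $2\varepsilon$;
- $Q_n>\varepsilon^{-1/4}$, which has probability at most $e^2\varepsilon^{1/4}$.

Suppose that none of them occurs and that $w_n\notin B_{n-1}$. Then $\varepsilon a\le|w_n-w|P\le a$. By (4),
$$u_i=\Delta_{\tau_i}\big(\theta+\iota(wP),(w_n-w)P\big).$$
Lemma 3 therefore supplies an index $i$ with $c\varepsilon\le|u_i|\le\varepsilon$. For this $i$, Taylor's formula and Lemma 4(a) give
$$|1-V_n|\le e_J+|s_i'(Y^i)|\le e_J+\frac{e_J}{c\varepsilon}+C_0\varepsilon(\varepsilon^{-1/4}+e_J)^2.$$
If $C_0\sqrt\varepsilon<\beta$, the right side is less than $\beta$ with probability tending to one. So the upper limit in (8) is at most $3\varepsilon+e^2\varepsilon^{1/4}$. Letting $\varepsilon\to0$ proves (8).

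**Step 2: the event $A=\{V_n\le1-\beta\text{ for all }1\le n\le J\}$ has probability tending to zero.**

Let $\pi$ be the conditional law of $w$ given $(\theta,Y)$. Thus $\pi(v)$ is proportional to $G(Y-a_v)$, where $a_v=F_\theta(vP)$. Put $q_n=\pi(B_{n-1})/\pi(B_n)$. Then
$$\prod_{n=1}^Jq_n=\pi(w),\qquad \mathbb P(w_n\notin B_{n-1}\mid\theta,w,Z)=1-q_n,\qquad \mathbb E[q_n^{-1}\mid\mathcal G_n]=2.$$
The last identity holds because $B_n$ has two halves. We have $\log(1/q)\le(1-q)/\sqrt q$ for $0<q\le1$. So Cauchy–Schwarz and (8) give
$$\frac1J\,\mathbb E\Big[\mathbf 1_A\log\frac1{\pi(w)}\Big]\le\Big(\frac2J\sum_{n=1}^J\mathbb E[\mathbf 1_A(1-q_n)]\Big)^{1/2}\longrightarrow0.\tag{12}$$

On the other hand, $|a_v|\le H(2^JP)^\alpha$ for all $v$. Hence
$$\begin{aligned}\mathbb E\,\pi(w)&=2^{-J}\,\mathbb E\int\frac{\sum_vG(y-a_v)^2}{\sum_vG(y-a_v)}\,dy\le2^{-J}\,\mathbb E\int\max_vG(y-a_v)\,dy\\&\le2^{-J}\big(1+2H(2^JP)^\alpha\big)\le C2^{-\kappa J}.\end{aligned}$$
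So $\pi(w)\le2^{-\kappa J/2}$ with probability tending to one. Together with (12), this forces $\mathbb P(A)\to0$.

**Step 3: conclusion.** By the law of total variance, $V_J,V_{J-1},\dots,V_1$ is a nonnegative supermartingale. The maximal inequality gives
$$\mathbb EV_J\ge(1-\beta)\,\mathbb P(A^c).$$
Since $\beta$ was arbitrary, $\liminf\mathbb EV_J\ge1$. Therefore
$$\mathbb E\big(\mathbb E[Z\mid\theta,Y]^2\big)=1-\mathbb EV_J\longrightarrow0.$$
The first identity in (6) completes the proof. ∎

## 4. Proof of Theorem 1

### From averages to individual functions

Let $U_L$ be uniform on $[0,L]$. For a Schwartz function $K$ and a real random variable $\xi$, write
$$[\xi]_K=\|K*\operatorname{law}(\xi)\|_1.$$
From now on $\theta$ is a fixed parameter inside these brackets. The quantity $[\xi]_K$ is convex in the law of $\xi$ and is unchanged by adding a constant to $\xi$. It also satisfies
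$$\big|[\xi]_K-[\xi']_K\big|\le\|K'\|_1\,\mathbb E|\xi-\xi'|.\tag{13}$$

**Lemma 6.** *Let $T$ be a random variable with values in $[0,\ell]$, and let $\varphi$ be $\eta$-Lipschitz. For all $\theta\in X$ and $L>0$,*
$$[(F_\theta+\varphi)(U_L)]_K\le\frac1L\int_0^L[F_{\theta+\iota(t)}(T)]_K\,dt+C_K\Big(\frac\ell L+\eta\ell\Big).$$

*Proof.* Take $T$ independent of $U_L$. The laws of $U_L$ and $U_L+T$ differ by at most $2\ell/L$ in total variation norm. Replace $U_L$ by $U_L+T$, condition on $U_L=t$, and use convexity, (3) and (13). ∎

Fix $\Lambda>0$, and let
$$\mathcal F=\{F_\theta+\varphi:\theta\in X,\ \operatorname{Lip}(\varphi)\le\Lambda\}.$$
For $\Lambda$ large, $\mathcal F$ contains $W$ and the function $f$ of Theorem 2. There is a constant $H_1$ such that $|f(x)-f(x')|\le H_1|x-x'|^\alpha$ whenever $f\in\mathcal F$ and $|x-x'|\le1$. Write $\nu_f$ for the law of $f(U_1)$.

By (3), the family $\mathcal F$ is closed under the blow-ups
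$$f_{x,n}(t)=\lambda^{-n}f(x+b^{-n}t),\qquad x\in\mathbb R,\ n\ge0.$$
The Lipschitz part of $f_{x,n}$ has constant at most $\Lambda\gamma^n$. Since $\lambda^{-n}f(U_1)$ has the law of $f_{0,n}(U_{b^n})$, Lemma 6 gives
$$\sup_{f\in\mathcal F}[\lambda^{-n}f(U_1)]_K\le\sup_\theta\,b^{-n}\int_0^{b^n}[F_{\theta+\iota(t)}(T)]_K\,dt+C\ell\gamma^n.\tag{14}$$

Take $K=G'$ and let $T$ be uniform on $\{0,\dots,2^J-1\}$. By (2), the upper limit of the right side as $n\to\infty$ is at most $\epsilon_J$. By Proposition 5, the left side tends to zero.

Put $G_\delta(y)=\delta^{-1}G(y/\delta)$, $p_\delta=G_\delta*\nu_f$, and $\mathcal I_f(\delta)=\int p_\delta'^2/p_\delta$. The Fisher information $\mathcal I_f(\delta)$ is nonincreasing in $\delta$, because convolution does not increase it. Applying (6) at the scales $\delta=\lambda^n$, we obtain
$$\sup_{f\in\mathcal F}\delta^2\mathcal I_f(\delta)\longrightarrow0\qquad(\delta\to0).\tag{15}$$
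By (6) we also have $\delta^2\mathcal I_f(\delta)\le1$ for every $\delta$.

### A moment bound

Let $\mathcal D_n$ be the partition of $\mathbb R$ into the intervals $[j\lambda^n,(j+1)\lambda^n)$. For $0<q\le1$ put
$$\Theta_q(n)=\sup_{f\in\mathcal F}\sum_{D\in\mathcal D_n}\nu_f(D)^{1+q}\le1.$$

Let $\mathcal P_n$ be the partition of $[0,1]$ into $\lceil b^n\rceil$ equal intervals. For $I\in\mathcal P_n$, let $\nu_I$ be the image under $f$ of normalized Lebesgue measure on $I$. If $x$ is the left endpoint of $I$, then $\nu_I(D)\le2\nu_{f_{x,n}}(\lambda^{-n}D)$. Hence
$$\sum_{D\in\mathcal D_{n+k}}\nu_I(D)^{1+q}\le4\Theta_q(k).\tag{16}$$

**Lemma 7.** *For every $\varepsilon\in(0,1)$ there are $q\in(0,1]$ and $C$ such that $\Theta_q(n)\le C\lambda^{nq(1-\varepsilon)}$ for all $n$.*

*Proof.* We first prove a submultiplicative inequality of Peres–Solomyak type [PS]:
$$\Theta_q(n+k)\le C_1\Theta_q(n)\Theta_q(k),\tag{17}$$
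where $C_1\ge1$ is independent of $q$.

For $D\in\mathcal D_{n+k}$, let $l(D)$ be the total length of the intervals $I\in\mathcal P_n$ with $\nu_I(D)>0$. Hölder's inequality gives
$$\nu_f(D)^{1+q}\le l(D)^q\sum_I|I|\,\nu_I(D)^{1+q}.$$
Let $R=(2H_1+1)\lambda^n$. If $\nu_I(D)>0$ and $x\in I$, then $l(D)\le\nu_f([f(x)-R,f(x)+R])$. By (16),
$$\sum_D\nu_f(D)^{1+q}\le4\Theta_q(k)\int\nu_f([y-R,y+R])^q\,d\nu_f(y).$$
Each interval $[y-R,y+R]$ meets a bounded number of cells of $\mathcal D_n$. So the integral is at most a constant, depending only on $H_1$, times $\Theta_q(n)$. This proves (17).

Next we find one good scale. Put $C_2=2G(1)^{-2}$, and fix $A>0$ with $C_1C_2\le e^{\varepsilon A}$. For a large integer $n_0$, put
$$\delta=\lambda^{n_0},\qquad q=\frac A{\log(1/\delta)}\le1.$$
For $\delta\le t\le1$ we have $p_t^q\le\delta^{-q}=e^A$. The heat equation $\partial_tp_t=tp_t''$ gives
$$-\frac d{dt}\int p_t^{1+q}=q(1+q)\,t\int p_t^{q-1}p_t'^2\le2qe^A\,t\,\mathcal I_f(t).$$
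Therefore
$$\int p_\delta^{1+q}\le1+\frac{2Ae^A}{\log(1/\delta)}\int_\delta^1t^2\mathcal I_f(t)\,\frac{dt}t.$$
By (15), we can fix $n_0$ so large that the right side is at most $2$ for all $f\in\mathcal F$.

On each $D\in\mathcal D_{n_0}$ we have $p_\delta\ge G(1)\nu_f(D)/\delta$. Hence $\Theta_q(n_0)\le C_2\delta^q=C_2e^{-A}$. Now (17) gives
$$\Theta_q(jn_0)\le e^{-jA(1-\varepsilon)}=\lambda^{jn_0q(1-\varepsilon)}.$$
One more application of (17) covers all $n$. ∎

### The dimension of the graph

Let $f\in\mathcal F$, and let $\mu$ be the law of $(U_1,f(U_1))$. Take $\varepsilon$ small and $q$ as in Lemma 7. Put
$$s=1+(1-\alpha)(1-\varepsilon),\qquad k=\lfloor n(1-\alpha)/\alpha\rfloor.$$
The rectangles $I\times D$, with $I\in\mathcal P_n$ and $D\in\mathcal D_{n+k}$, have both sides comparable to $b^{-n}$. By (16) and Lemma 7,
$$\sum_{I,D}\mu(I\times D)^{1+q}\le4b^{-nq}\Theta_q(k)\le Cb^{-nqs}.$$

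Call such a rectangle *heavy* if its mass exceeds $b^{-n(s-\varepsilon)}$. The heavy rectangles of level $n$ have total mass at most $Cb^{-nq\varepsilon}$. Let $\Gamma_N$ be the complement of the union of all heavy rectangles of levels $n\ge N$. Then $\mu(\Gamma_N)\to1$, and
$$\mu(\Gamma_N\cap B(z,r))\le C_Nr^{s-\varepsilon}\qquad\text{for all }z\text{ and }r>0.$$
By the mass distribution principle, every set of positive $\mu$-measure has dimension at least $s-\varepsilon$.

Let $\varepsilon\to0$, and apply this to $f=W(j+\cdot)$, where $E\cap[j,j+1]$ has positive measure. This gives the lower bound $2-\alpha$. The upper bound follows from Hölder continuity. ∎

## 5. Proof of Theorem 2

For absolute continuity we need a summable rate in the smoothing estimate. We obtain it by applying Proposition 5 on many disjoint ranges of scales.

Write $b=b_1/b_2$ with $b_1,b_2\in\mathbb N$. Put $P_j=(b_1b_2)^j$ and $\zeta=\max(\lambda,\gamma)<1$. For every integer $v$, the coordinates of $\iota(vP_j)$ with $|k|\le j$ vanish. Summing the remaining terms of the series gives
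$$|F_{\theta+\iota(vP_j)}(t)-F_\theta(t)|\le C\zeta^j\max(1,|t|)\qquad(v\in\mathbb Z).\tag{18}$$

Choose a Schwartz function $\psi$ whose Fourier transform has compact support and equals $1$ near $0$. Put $\psi_\delta(y)=\delta^{-1}\psi(y/\delta)$ and $K=\psi_\lambda-\psi$. The transform $\widehat K$ has compact support away from $0$, and $\widehat{G'}$ vanishes only at $0$. So $K=K_1*G'*K$ for some Schwartz function $K_1$. For independent $\xi$ and $\xi'$ it follows that
$$[\xi+\xi']_K\le\|K_1\|_1\,[\xi]_{G'}\,[\xi']_K.\tag{19}$$
Define
$$a(L)=\sup_{\theta\in X}[F_\theta(U_L)]_K.$$

**Lemma 8.** *We have $a(L)\le C(\log L)^{-3}$ for $L\ge2$.*

*Proof.* Given $L\ge2$, let $j$ be least with $\zeta^j\le L^{-2}$, and put $P=P_j$. Let $J=J(L)$ be least with $P\le2^{\kappa J}$. Note that $J(L)\to\infty$ as $L\to\infty$.

Take $w$ uniform on $\{0,\dots,2^J-1\}$ and independent of $U_L$. Put
$$T=wP+U_L,\qquad \ell=2^JP+L,\qquad \Phi(\theta)=[F_\theta(T)]_K.$$
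By (3) and (18),
$$F_\theta(T)=F_\theta(wP)+F_\theta(U_L)+O(1/L).$$
For fixed $\theta$, the two main terms are independent. So (13), (19) and Proposition 5 give
$$\int\Phi\,dm\le C\epsilon_J\,a(L)+C/L.\tag{20}$$

Let $j'$ be least with $\ell\zeta^{j'}\le1/L$. By (13) and (18), the function $t\mapsto\Phi(\theta+\iota(t))$ changes by $O(1/L)$ when $t$ is shifted by any integer multiple of $P_{j'}$. It is also bounded by $\|K\|_1$. Hence, for every $L'$, its means over $[0,L']$ and over $[0,P_{j'}]$ differ by $O(1/L+P_{j'}/L')$.

Letting $L'\to\infty$ and using (2) shows that the mean over $[0,P_{j'}]$ is $\int\Phi\,dm+O(1/L)$. Lemma 6 now yields, for every $L'$,
$$a(L')\le\int\Phi\,dm+C\Big(\frac1L+\frac{P_{j'}+\ell}{L'}\Big).$$

Each of $P$, $2^J$, $\ell$ and $P_{j'}$ is bounded by a fixed power of $L$. Together with (20), this gives a constant $B>1$ such that
$$a(L')\le C\epsilon_{J(L)}\,a(L)+C/L\qquad\text{for all }L\ge2,\ L'\ge L^B.\tag{21}$$

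Choose $L_0\ge2$ so that $C\epsilon_{J(L)}\le B^{-4}$ for all $L\ge L_0$, and put $L_i=L_0^{B^i}$. Then $a(L_{i+1})\le B^{-4}a(L_i)+C/L_i$, which implies $a(L_i)=O(B^{-3i})$. For $L_{i+1}\le L'\le L_{i+2}$, applying (21) with $L=L_i$ gives
$$a(L')=O(B^{-3i})=O((\log L')^{-3}).$$
For smaller arguments use $a\le\|K\|_1$. ∎

### Absolute continuity

Apply (14) with $T=U_\ell$ and $\ell=\gamma^{-n/2}$. Uniformly in $f\in\mathcal F$,
$$\|(\psi_{\lambda^{n+1}}-\psi_{\lambda^n})*\nu_f\|_1=[\lambda^{-n}f(U_1)]_K\le a(\gamma^{-n/2})+C\gamma^{n/2}\le Cn^{-3}.$$
Thus $\psi_{\lambda^n}*\nu_f$ converges in $L^1$. It also converges to $\nu_f$ as a distribution. So $\nu_f$ has a density $\rho_f$, and
$$\|\rho_f-\psi_{\lambda^n}*\nu_f\|_1\le Cn^{-2}.$$

Where $\rho_f>2\|\psi\|_\infty\lambda^{-n}$, we have $\rho_f\le2|\rho_f-\psi_{\lambda^n}*\nu_f|$. This gives the uniform tail bound
$$\nu_f\{\rho_f>R\}\le C(\log R)^{-2}\qquad(R>1,\ f\in\mathcal F).\tag{22}$$

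### Level sets

Disintegrate $\mathrm{Leb}|_{[0,1]}=\int\mu_y\,d\nu_f(y)$, where $\mu_y$ is a probability measure on $f^{-1}(y)\cap[0,1]$. For a dyadic interval $I\subset[0,1]$, let $\rho_I$ be the density of $f_*(\mathrm{Leb}|_I)$. Then $\mu_y(I)=\rho_I(y)/\rho_f(y)$ for $\nu_f$-almost every $y$.

Suppose that $I$ has length $2^{-k}$ and left endpoint $x_I$. Choose $n$ with $b^{-n-1}<2^{-k}\le b^{-n}$. Then $\gamma^n\le b\,2^{-k(1-\alpha)}$, and
$$\rho_I(y)\le\gamma^n\rho_{f_{x_I,n}}(\lambda^{-n}y)\qquad\text{for almost every }y.$$
By (22), for each $\varepsilon>0$,
$$\mathrm{Leb}\{x\in I:\rho_I(f(x))>b\,2^{-k(1-\alpha-\varepsilon)}\}\le C_\varepsilon2^{-k}k^{-2}.$$

Sum over $I$ and $k$, and apply the Borel–Cantelli lemma. Let $I_k(x)$ be the dyadic interval of length $2^{-k}$ containing $x$. For $\nu_f$-almost every $y$ and $\mu_y$-almost every $x$, we obtain
$$\liminf_{k\to\infty}\frac{\log\mu_y(I_k(x))}{\log2^{-k}}\ge1-\alpha.$$
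By Billingsley's lemma, $\dim_H(f^{-1}(y)\cap[0,1])\ge1-\alpha$.

For the upper bound, let $N_k(y)$ count the dyadic intervals $I\subset[0,1]$ of length $2^{-k}$ with $y\in f(I)$. Then $\int N_k\,dy\le H_12^{k(1-\alpha)}$. So for every $\varepsilon>0$,
$$\sum_k2^{-k(1-\alpha+\varepsilon)}N_k(y)<\infty$$
for Lebesgue-almost every $y$, and hence for $\nu_f$-almost every $y$. These level sets have dimension at most $1-\alpha$. ∎

## 6. The Lipschitz hypothesis is sharp

**Proposition 9.** *Let $b\ge2$ be an integer and let $\alpha<\eta<1$. There is an $\eta$-Hölder periodic function $g$ with the following properties. The function $W$ is not Hölder of any exponent greater than $\alpha$. For some $E\subset[0,1]$ of full measure, $W(E)$ is Lebesgue null and the graph of $W$ over $E$ has Hausdorff dimension less than $2-\alpha$.*

*Proof.* Let $\phi:[0,1]\to[0,1]$ be the Cantor function of the symmetric Cantor set with ratio $r=2^{-1/\eta}<1/2$. It is $\eta$-Hölder. For each $i\ge0$ it is constant on each of $2^i$ gaps of length $(1-2r)r^i$. So $\phi(U_1)$ is a discrete random variable of finite entropy.

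For small $\varepsilon>0$, put $g(x)=\phi(1-|x|/\varepsilon)$ when $|x|\le\varepsilon$, and $g(x)=0$ elsewhere on $[-1/2,1/2]$. The first assertion follows from (1). The entropy $h>0$ of $g(U_1)$ tends to zero with $\varepsilon$. Choose $\varepsilon$ so that
$$s:=\frac{2h}{\log(1/\lambda)}<1-\alpha.$$

Let $p(y)=\mathbb P(g(U_1)=y)$, and define
$$E_N=\Big\{x\in[0,1]:\prod_{0\le k<n}p(g(b^kx))\ge e^{-2hn}\text{ for all }n\ge N\Big\}.$$
By Birkhoff's theorem, $E=\bigcup_NE_N$ has full measure. For $n\ge N$, the vector $(g(b^kx))_{0\le k<n}$ takes at most $e^{2hn}$ values on $E_N$. So $W(E_N)$ is covered by $e^{2hn}$ intervals of length $O(\lambda^n)$, and has upper box dimension at most $s$. In particular it is Lebesgue null. The graph over $E_N$ lies in $[0,1]\times W(E_N)$, so it has dimension at most $1+s<2-\alpha$. ∎
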